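\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbf{C}}
\newcommand{\PP}{\mathbf{P}^1}
\newcommand{\J}{\mathcal{J}}
\newcommand{\del}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\e}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\begin{center}
{\Large\bf The Obstruction to Local Integrability of\\ CR Structures and CR Vector Bundles}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\medskip
\noindent{\bf Abstract:} We determine the obstruction to the local embedding of a smooth strictly pseudoconvex CR manifold of dimension three. Every such structure comes from an equation $y''=a+by'$, whose coefficients are holomorphic on a strictly pseudoconvex domain in $\C^2$ and smooth up to the boundary. It is embeddable exactly where $a$ and $b$ continue analytically across the boundary. There are corresponding results for CR vector bundles, and for Lorentzian CR structures of dimension nine or more. In a holomorphic family on a contact three-manifold, either all members are embeddable at a given point, or only a pluripolar set of them is.

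\tableofcontents

\noindent\textbf{Introduction}. A CR structure of hypersurface type on $M^{2n-1}$ is described by its bundle $\J$ of $(1,0)$-forms, which has rank $n$ and generates a differential ideal. It is \emph{embeddable at} $q\in M$ if, near $q$, $\J$ is spanned by the differentials of $n$ functions. A CR vector bundle $E$ is given in a frame by a matrix $\omega$ of 1-forms with $d\omega+\omega\wedge\omega\equiv0$ mod $\J$. A \emph{CR frame} is an invertible matrix $A$ with $dA+\omega A\equiv0$ mod $\J$. Our questions are local, and all data are of class $C^\infty$.

For strictly pseudoconvex $M$ of dimension at least seven, embeddings and CR frames always exist; see Gong and Webster [9] and the references there. In dimension three both problems are obstructed, and one wants to know what the obstruction is. The linear model is completely understood. Lewy [21] saw that the solvability of his equation is a matter of real analyticity. Greiner, Kohn and Stein [10] proved that it is solvable near a point if and only if a Cauchy--Szeg\H o integral of the right-hand side continues analytically past that point. We shall show that the two nonlinear problems have an answer of the same kind.

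The answer rests on a normal form. Write $w=(x,y,z)\in\C\times\C\times\C^m$, where $m=n-2$; in dimension three $z$ is absent. Let $\Omega=\{r<0\}$ be a smooth domain near a boundary point $w_0$, with $r_y(w_0)\neq0$. Let $a$, $b$ and $c=(c_1,\dots,c_m)$ be holomorphic on $\Omega$ and smooth on $\ov\Omega$. We consider the ordinary differential system
\[
y''=a(w)+b(w)y',\qquad z'=c(w), \tag{0.1}
\]
or, with $p=y'$, the vector field
\[
D=\del_x+p\,\del_y+c\cdot\del_z+(a+bp)\del_p \tag{0.2}
\]
on $\ov\Omega\times\C$. Put
\[
\Sigma=\{Dr=0\}=\{(w,p(w)):w\in\ov\Omega\},\qquad p(w)=-(r_x+c\cdot r_z)/r_y .
\]
We identify $\Sigma$ with $\ov\Omega$ as a smooth manifold. We call the system \emph{admissible} if
\[
|D^2r|<\ov DDr\quad\text{at }(w_0,p(w_0)). \tag{0.3}
\]
This says that the solution curves tangent to $\del\Omega$ touch it from outside, nondegenerately. The forms
\[
dp-(a+bp)\,dx,\qquad dy-p\,dx,\qquad dz-c\,dx \tag{0.4}
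\]
are then the $(1,0)$-forms of a formally integrable almost complex structure on $\Sigma$, smooth up to the boundary. We call any manifold with such a structure a \emph{complex manifold with boundary}. Holomorphic bundles on it are defined by a matrix $\omega$ as above. Thus $\del\Sigma$ is a CR manifold. Its structure is not the one which $\del\Omega$ inherits from $\C^n$. A square matrix $C(w)$, holomorphic on $\Omega$ and smooth on $\ov\Omega$, defines a bundle $E_C$ on $\Sigma$, and on $\del\Sigma$, by $\omega=-C\,dx$.

We say that a function on $\Omega$ \emph{continues across} $w_0$ if, near $w_0$, it is the restriction of a function holomorphic in a full neighborhood.

\begin{theorem}
Let $M$ be a strictly pseudoconvex CR manifold of dimension three, $E$ a CR vector bundle on $M$, and $q\in M$. Then the germ $(M,E,q)$ is isomorphic to $(\del\Sigma,E_C,w_0)$, for an admissible equation $y''=a+by'$ on a strictly pseudoconvex domain $\Omega\subset\C^2$, and some $C$.

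For any such representation, $M$ is embeddable at $q$ if and only if $a$ and $b$ continue across $w_0$. When this holds, $E$ has a CR frame near $q$ if and only if $C$ continues across $w_0$.
\end{theorem}

In the normal form, therefore, embeddability is a \emph{linear} condition on the data. Theorem (0.1) comes from the following result, valid in every dimension. It also decides the Newlander--Nirenberg problem at each boundary point with a negative Levi eigenvalue.

\begin{theorem}
{\rm a)} For an admissible system, $\del\Sigma$ is embeddable at $w_0$ if and only if $a,b,c$ continue across $w_0$. When this holds, $E_C$ has a CR frame on $\del\Sigma$ near $w_0$ if and only if $C$ continues across $w_0$.

{\rm b)} Let $X$ be a complex manifold with boundary, $E$ a holomorphic bundle on $X$, and $q$ a boundary point where the Levi form has a negative eigenvalue. Then the germ $(X,E,q)$ is isomorphic to $(\Sigma,E_C,w_0)$, for some admissible system and some $C$.
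\end{theorem}

The criterion has a consequence in which the normal form no longer appears. Let $M$ be a contact three-manifold and $T\subset\C^m$ a connected open set. A \emph{holomorphic family} of CR structures and bundles is a family of operators $W_\tau+\Gamma_\tau$, smooth on $M\times T$ and holomorphic in $\tau\in T$. Here $W_\tau$ and $\ov W_\tau$ are vector fields spanning the complexified contact planes, $W_\tau$ being of type $(0,1)$, and $\Gamma_\tau=\omega_\tau(W_\tau)$ is a matrix, possibly zero.

\begin{theorem}
In a holomorphic family, let $T'$ be the set of $\tau$ for which the structure is embeddable at $q$ and the bundle has a CR frame near $q$. Then either $T'=T$ or $T'$ is pluripolar.
\end{theorem}

For example, if $\ov L+\tau\phi L$ is embeddable at $q$ for a set of real $\tau$ of positive length in the disc $|\tau\phi(q)|<1$, then it is so for every $\tau$ in the disc.

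We prove theorem (0.2a) in sections 1 and 2, and theorem (0.2b) in section 3. In section 4 we realize a three-dimensional structure as a concave boundary, together with its bundle and its parameters. This gives theorem (0.1), and leads to theorem (0.3) in section 5. In section 6 we write out the result on the Heisenberg group, and treat Lorentzian structures of dimension at least nine. Lorentzian structures of dimensions five and seven are covered here only when they are boundaries.

We close the introduction with a word on earlier work. Nonembeddable structures were found by Nirenberg [23] in dimension three, and by Jacobowitz and Treves [15] in Lorentzian signature. LeBrun [19] showed that the twistor CR manifold of a conformal three-manifold is embeddable only if the conformal structure is real analytic. The boundary Newlander--Nirenberg problem was solved at strictly pseudoconvex points by Catlin [3] and by Hanges and Jacobowitz [11]. Hill [12] gave counterexamples with one negative eigenvalue. \emph{Global} embeddability near the standard three-sphere was analyzed by Burns and Epstein [2], Lempert [20] and Bland [1]. It is a different condition, which can fail for real analytic structures.

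Two of our tools are old. The extension to the concave side is due to Kiremidjian [16]; see also [1], [20]. The correspondence between neighborhoods of rational curves and second order equations is due to LeBrun and to Hitchin [13] (see [7] for an account). It rests on Kodaira's theorem [18], and its analogue for bundles is Ward's construction [24]. What we add is a local form of this correspondence, valid up to the boundary, and the proof that it turns embeddability into analytic continuation.

\section{Initial normalization}

Here we show that an embedding of $\del\Sigma$ yields first integrals of $D$, close to those of $y''=0$, $z'=0$.

We first justify the definition of $\Sigma$. By (0.3), $(\lambda D+\ov\lambda\,\ov D)Dr\ne0$ for $\lambda\neq0$. So $\Sigma$ is transverse to the real planes defined by $D$. The forms (0.4) span the $(1,0)$-forms annihilating $D$. Hence they and their conjugates form a coframe on $\Sigma$. Over $\Omega$, local holomorphic first integrals of $D$ restrict to holomorphic coordinates on $\Sigma$. Formal integrability holds up to the boundary by continuity.

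We need a familiar gluing argument; compare [11].

\begin{lemma}
If the boundary of a complex manifold with boundary $X$ is embeddable at $q$, then $X$ has holomorphic coordinates near $q$, smooth up to the boundary.
\end{lemma}

\begin{proof}
Let $\rho$ be a defining function, and $f$ a smooth extension of a CR function. Suppose $\ov\del f=\rho^k\alpha$. Then $\ov\del\rho\wedge\alpha=0$ on the boundary, by the CR equations if $k=0$, and by $\ov\del{}^2=0$ if $k>0$. Thus $\alpha=\beta\,\ov\del\rho+O(\rho)$, and subtracting $\beta\rho^{k+1}/(k+1)$ from $f$ raises $k$ by one. By Borel's lemma the embedding extends to a map $f$ with $\ov\del f$ flat on the boundary. It is a diffeomorphism onto one side of a hypersurface in $\C^n$. The transported structure agrees with the standard one to infinite order along this hypersurface. We extend it by the standard structure on the other side, and apply the Newlander--Nirenberg theorem.
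\end{proof}

The following changes preserve the form (0.1), admissibility, and the property that $a,b,c$ continue across $w_0$: translations, multiplication of the coordinates by nonzero constants, and
\[
\tilde y=y+\alpha x+\beta x^2+\ell\cdot z,\qquad \tilde z=z+\gamma x .
\]
In the last case $\tilde p=D\tilde y=p+\alpha+2\beta x+\ell\cdot c(w)$, and $D\tilde p$ is again affine in $\tilde p$. We may therefore assume
\[
w_0=0,\quad a(0)=0,\quad c(0)=0,\quad r=2\re y+Q(x,z)+\cdots. \tag{1.1}
\]
Here $Q$ is a real quadratic form. The dots have weight at least three, when $x,z,p$ have weight one and $y$ has weight two. Condition (0.3) now says that $Q(x,0)$ is positive definite. After rescaling $x$ and $z$, we also have $|Q|\le1/10$ for $|x|,|z|\le1$. We use maximum norms throughout.

Now pull back by the dilation $(\e x,\e^2y,\e z,\e p)$, multiplying $r$ by $\e^{-2}$ and $D$ by $\e$. This gives admissible systems $r^\e$, $D^\e$, $\Omega^\e$, $\Sigma^\e$. As $\e\to0$ they converge with all derivatives, on bounded sets, to the model
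\[
r^0=2\re y+Q,\qquad D^0=\del_x+p\,\del_y,\qquad \Sigma^0:\ p=-Q_x .
\]
The first integrals
\[
F^0=(p,\ y-px,\ z)
\]
are holomorphic coordinates $(p,v,z)$ on $\Sigma^0$. In them the defining function is $2\re v+\min_x(2\re px+Q)$, which is strictly concave in $p$. In particular the Levi form of $\del\Sigma$ always has a negative eigenvalue.

\begin{lemma}
Suppose that $\del\Sigma$ is embeddable at $0$. Let
\[
K=\{|x|\le1,\ y=-1/8,\ |z|\le1,\ |p|\le2\}.
\]
For small $\e$ there are holomorphic maps $F^\e$ from a neighborhood of $K$ to $\C^n$, with $D^\e F^\e=0$, and $F^\e\to F^0$ uniformly on $K$.
\end{lemma}

\begin{proof}
Lemma (1.1) gives holomorphic coordinates $f=(f_1,f_2,f_3)$ on $\Sigma$, vanishing at $0$, with $df(0)=(dp,dy,dz)$. Let $f^\e$ be the pull-back of $(\e^{-1}f_1,\e^{-2}f_2,\e^{-1}f_3)$ by the dilation. By Taylor's formula, $f^\e$ converges with all derivatives to $(p,\,y-px+g,\,z)$, where $g$ is a quadratic form in $p,z,\ov p,\ov z$. The limit is holomorphic on $\Sigma^0$, so $g=g(p,z)$ is holomorphic. After replacing $f_2$ by $f_2-g(f_1,f_3)$, we have $f^\e\to F^0|_{\Sigma^0}$.

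On $K$ we have $r^0\le-1/4+1/10$. The leaf of $D^0$ through a point of $K$ is a complex line, on which $r^0$ is a strictly convex quadratic function. It meets $\Sigma^0$ transversely at the minimum point. Along the segment to that point $r^0$ decreases. So all these segments lie in a compact subset of $\Omega^0\times\C$.

We use the continuous dependence of flows and the implicit function theorem. For small $\e$, the complex flow of $D^\e$ then defines a projection $\pi^\e$ along the leaves, from a neighborhood of $K$ to the interior of $\Sigma^\e$, and $\pi^\e\to\pi^0$. Put $F^\e=f^\e\circ\pi^\e$. Near an interior point of $\Sigma^\e$, $f^\e$ extends as a holomorphic first integral, and $F^\e$ is locally its composite with a holomorphic flow map. Finally $F^\e\to F^0\circ\pi^0=F^0$.
\end{proof}

\section{An analytic continuation argument}

The first integrals of lemma (1.2) are defined only near one slice $y=\text{const}$. Because of the special form of $D$, they nevertheless determine $a,b,c$ on a polydisc of fixed size.

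\begin{lemma}
There is an $\eta>0$, depending only on $m$, with the following property. Let $a,b,c$ be holomorphic near $\Delta=\{|x|\le1,\ y=0,\ |z|\le1\}$. Let $F$ be holomorphic near $\Delta\times\{|p|\le2\}$ with $DF=0$, and let $|F-F^0|<\eta$ on this set. Then the germs of $a,b,c$ at $0$ extend holomorphically to $P=\{|w|<1/4\}$.
\end{lemma}

\begin{proof}
We first solve a nonlinear factorization problem for each $w\in P$. Put
\[
\Theta(s,U,Z)=F(U,0,Z,1/s),\qquad 1/2\le|s|\le2,\quad |U|,|Z|\le1 .
\]
It differs by less than $\eta$ from $\Theta^0=(1/s,-U/s,Z)$. Let $\mathcal A$ be the Banach algebra of absolutely convergent Laurent series on $|\zeta|=1$. Let $\mathcal A_k$ be the closed span of the $\zeta^{-j}$, $j\ge k$, and $\Pi$ the projection on $\mathcal A_1$. We consider the equation
\[
\Pi\,\Theta(g_w+\gamma)=0,\qquad g_w=(1/\zeta,\ x-y/\zeta,\ z), \tag{2.1}
\]
for $\gamma\in\mathcal B=\mathcal A_3\oplus\mathcal A_2\oplus\mathcal A_1^m$.

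For $w\in P$ and $\|\gamma\|<1/8$, the components of $g_w+\gamma$ satisfy $\|s\|,\|1/s\|\le8/7$ and $\|U\|,\|Z\|\le5/8$. So we may substitute them into the Laurent series of $\Theta$. The left side of (2.1) is thus holomorphic in $(w,\gamma)$, and it differs by $O(\eta)$ from the same expression with $\Theta^0$. The latter vanishes at $\gamma=0$, since $\Theta^0(g_w)=(\zeta,y-x\zeta,z)$. Its derivative there is
\[
\gamma\mapsto\big(-\zeta^2\gamma_1,\ -\zeta\gamma_2+(x\zeta^2-y\zeta)\gamma_1,\ \gamma_3\big).
\]
This is a triangular isomorphism $\mathcal B\to\mathcal A_1^n$, with inverse bounded uniformly on $P$. By Cauchy's estimates and the contraction principle, we can fix $\delta$ and then $\eta$ so that (2.1) has exactly one solution $\gamma(w)$ with $\|\gamma\|<\delta$. It is holomorphic in $w\in P$.

The curve $(s,U,Z)=g_w+\gamma(w)$ is holomorphic for $1<|\zeta|\le\infty$. Near $\zeta=\infty$ it is a graph
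\[
U=x-ys+\sum_{k\ge2}U_k(w)s^k,\qquad Z=z+\sum_{k\ge1}Z_k(w)s^k, \tag{2.2}
\]
and all $U_k$, $Z_k$ are holomorphic on $P$.

Next we identify these curves for $w$ near $0$. With $\sigma=1/p$ and $V=\del_x+c\cdot\del_z$,
\[
\sigma D=\del_y+\sigma V-(a\sigma+b)\sigma^2\del_\sigma
\]
is holomorphic also at $\sigma=0$, and is transverse to $y=0$. Near $\Delta\times\{|\sigma|\le2\}$ it has first integrals $G$ equal to $(\sigma,x,z)$ on $y=0$. Expansion in powers of $\sigma$ gives
\[
G=\big(\sigma+\kappa(w)\sigma^2+O(\sigma^3),\ \ x-y\sigma+O(\sigma^2),\ \ z+O(\sigma)\big),\qquad\kappa(0)=0 .
\]
Near $\{w=0,\ |p|=1\}$ we have $F=\Theta\circ G$, since both sides are first integrals and they agree on $y=0$. Put $\zeta=p-\kappa(w)$, so that $1/\zeta=\sigma+\kappa\sigma^2+O(\sigma^3)$. As a function of $\zeta$, $G$ then has the form $g_w+\gamma$ with $\gamma\in\mathcal B$, and $\gamma\to0$ as $w\to0$. It solves (2.1), because $F(w,\zeta+\kappa)$ is holomorphic for $|\zeta|\le1$. By uniqueness, $\gamma=\gamma(w)$ for small $w$.

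We now use $w$ and the first component $s$ of $G$ as coordinates near $w=0$, $\sigma=0$. In these coordinates $D=V+p\,\del_y$, where
\[
p=s^{-1}+p_0(w)+p_1(w)s+\cdots ,
\]
and $D$ annihilates the series (2.2). The constant term of $DZ=0$ gives
\[
c=-\del_yZ_1 .
\]
So $c$ extends to $P$. From $DU=0$ we get $p=-VU/\del_yU$, with $\del_yU=-s+O(s^2)$. Hence each $p_k$ is a polynomial in $c$ and the first derivatives of the $U_j$, and extends to $P$. Finally, the terms in $s^{-1}$ and $s^0$ of $a+bp=Dp=Vp+p\,\del_yp$ give
\[
b=\del_yp_0,\qquad a=Vp_0+\del_yp_1 .
\]
Thus $a$ and $b$ extend to $P$.
\end{proof}

We can now prove theorem (0.2a). If $a,b,c$ continue, then $D$ is holomorphic near $(w_0,p(w_0))$. It has $n$ first integrals whose differentials span the forms (0.4), and these embed $\del\Sigma$. If $C$ continues as well, an invertible holomorphic solution of $DA=CA$ is a CR frame.

Conversely, let $\del\Sigma$ be embeddable at $0$. For small $\e$, lemma (1.2) allows us to apply lemma (2.1) to $D^\e$, after translating $y$ and the second component of $F^\e$ by $1/8$. The germs of the coefficients at $(0,-1/8,0)$ extend to the polydisc $P'$ of radius $1/4$ about this point. This polydisc contains the boundary point $0$. Also $P'\cap\Omega^\e$ is connected, since it contains $P'\cap\{\re y\le-1/8\}$ and $r^\e$ increases with $\re y$. So the extensions agree with the coefficients on all of $P'\cap\Omega^\e$, and $a,b,c$ continue across $0$.

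Suppose in addition that $E_C$, of rank $k$, has a CR frame $A$. We adjoin the equations $u'=C(w)u$ to (0.1). This is an admissible system on $\Omega\times\C^k$, with $(z,u)$ in place of $z$. Its CR manifold is $\del\Sigma\times\C^k$. It is embedded by the given embedding of $\del\Sigma$ together with $A^{-1}u$. By what we have just proved, $C(w)u$ continues across $(w_0,0)$. So $C$ continues across $w_0$. This proves theorem (0.2a).

\section{Rational curves and the normal form}

Here we prove theorem (0.2b). We close up the discs along which $X$ is concave into rational curves. The domain $\Omega$ will be the set of those curves which miss the boundary.

Extend the structure $J$ of $X=\{\rho\le0\}$, and the matrix $\omega$, smoothly past $q$, without regard to integrability. The Nijenhuis tensor vanishes at $q$. So there are coordinates $(\xi,v,Z)\in\C\times\C\times\C^m$ centered at $q$ in which $J-J^0$ vanishes to second order, $J^0$ being the standard structure. After a holomorphic polynomial change,
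\[
\rho=\rho^0+\cdots,\qquad \rho^0=2\re v-|\xi|^2+h(Z), \tag{3.1}
\]
where $h$ is a Hermitian form. The dots have weight at least three, $v$ having weight two. We pull back by $(\e\xi,\e^2v,\e Z)$ and divide $\rho$ by $\e^2$. Then $J\to J^0$, $\rho\to\rho^0$ and $\omega\to0$, with all derivatives on bounded sets, as $\e\to0$. We suppress $\e$ and take it as small as needed.

\medskip\noindent\textbf{A) Attaching a cap.} Fix $\delta>0$ so that $\rho^0<0$ on
\[
K=\{1/2\le|\xi|\le2,\ |v|\le\delta,\ |Z|\le\delta\}.
\]
Choose a smooth strictly pseudoconvex domain $N$ with $K\subset N\Subset\{\rho^0<0\}$. Near $\ov N$ the structures $J$ and $\omega$ are integrable. For $J$, the domain $N$ is still strictly pseudoconvex, and the square of the Euclidean norm is still strictly plurisubharmonic. Hence H\"ormander's estimates [14] hold on $N$, for functions and for sections of $E$, with constants independent of $\e$.

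Now $\ov\del_J$ of each coordinate function, and of each vector of the frame, tends to zero. So we can make them holomorphic on $N$ by corrections which tend to zero in $L^2$. By ellipticity these tend to zero with all derivatives on compact subsets. We cut the corrections off outside a neighborhood of $K$, and use them to change the coordinates and the frame. We also replace $\omega$ by its $(0,1)$-part. The convergence above is retained, and now
\[
J=J^0,\qquad\omega=0\qquad\text{near }K .
\]

Put $s=1/\xi$ and $U=-v/\xi$. The charts $(\xi,v,Z)$ and $(s,U,Z)$ make up the total space of the bundle $\mathcal O(1)\oplus\mathcal O^m$ over $\PP$. In it let
\[
Y=\{|\xi|<2,\ |v|<\delta,\ |Z|<\delta\}\cup\{|s|<1\}.
\]
The two pieces overlap inside $K$. We extend $J$ by $J^0$, and $\omega$ by $0$, over the second piece.

\medskip\noindent\textbf{B) The curves.} For $J^0$ we have the curves
\[
e^0_w(\zeta)=(\zeta,\ y-x\zeta,\ z),\qquad\zeta\in\PP ,
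\]
which in the second chart are the $g_w$ of (2.1). We seek $J$-holomorphic maps $e_w:\PP\to Y$ close to these, normalized in the second chart by
\[
e_w-e_w^0=\big(O(\zeta^{-3}),O(\zeta^{-2}),O(\zeta^{-1})\big)\quad\text{at }\zeta=\infty . \tag{3.2}
\]
At $J=J^0$, $w=0$, the linearized operator is $\ov\del$ on $\mathcal O(2)\oplus\mathcal O(1)\oplus\mathcal O^m$. It is onto, and the $3+2+m$ Taylor coefficients prescribed in (3.2) are coordinates on its kernel. So the normalized problem has invertible linearization in H\"older spaces. The implicit function theorem and elliptic regularity (see [22]) give unique solutions $e(w,\zeta)=e_w(\zeta)$, for $w$ in a small neighborhood of $0$ independent of $\e$. They are smooth in $(w,\zeta)$ and tend to $e^0$ in $C^3$. In the same way $e_w^*E$ has a unique holomorphic frame $A(w,\zeta)$ with $A(w,\infty)=I$. It is smooth in $(w,\zeta)$ and close to $I$.

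On $|\zeta|\le1$ the function $\rho\circ e_w$ is close to $2\re(y-x\zeta)-|\zeta|^2+h(z)$. It therefore has a unique, nondegenerate maximum, at an interior point $\zeta(w)$ close to $-\ov x$. Define
\[
r(w)=\rho(e(w,\zeta(w))),\qquad\Omega=\{r<0\}.
\]
Then $r$ is smooth, and
\[
r\to2\re y+|x|^2+h(z)\quad\text{in }C^2 . \tag{3.3}
\]

For $w\in\Omega$, the whole curve $e_w(\PP)$ lies in the open set where $J$ and $\omega$ are integrable. Hence, for a real direction $\nu$ in $w$-space, $\del_\nu e+J\del_{i\nu}e$ is a holomorphic section of $e_w^*TY$. The Taylor coefficients in (3.2) depend holomorphically on $w$, so they vanish for this section. By the invertibility of the linearization, the section is zero. Thus $e$ is holomorphic on $\Omega\times\PP$. Likewise the covariant $\ov w$-derivatives of $A$ are holomorphic on $\PP$ and vanish at $\infty$. So they vanish, and $A$ is a holomorphic frame of $e^*E$ on $\Omega\times\PP$.

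\medskip\noindent\textbf{C) The differential equation.} On $\ov\Omega\times\PP$ the differential $de$ is complex linear, by continuity, and onto, being close to $de^0$. Its kernel is a smooth line field, holomorphic over $\Omega$, and close to the one spanned by $\del_x+\zeta\del_y$.

On a fixed neighborhood of $\zeta=\infty$ we use $s\circ e$, again written $s$, as the fiber coordinate. There $e$ is given by
\[
U=x-ys+s^2\hat U(w,s),\qquad Z=z+s\hat Z(w,s),
\]
with $\hat U,\hat Z$ holomorphic in $s$, and small together with their $w$-derivatives. On the kernel, therefore,
\[
ds=0,\qquad dx=s(1+O(s))\,dy,\qquad dz=O(s)\,dy, \tag{3.4}
\]
with small constants in the $O$-terms. It follows that $dx\neq0$ on the kernel for all finite $\zeta$. So on $\ov\Omega\times\C$ the kernel is spanned by a field $D$ with $Dx=1$.

Put $p=Dy$ and $c=Dz$. These are entire in $\zeta$, and (3.4) gives $p=\zeta+O(1)$ and $c=O(1)$ at infinity. By Liouville's theorem, $c$ and $p-\zeta$ depend only on $w$. So we may take $p$ as the fiber coordinate. In the coordinates $(w,s)$ we have $D=\del_x+c\cdot\del_z+p\,\del_y$, and $p-1/s$ is holomorphic at $s=0$. Hence the entire function $Dp$ is $O(p)$, that is, $Dp=a(w)+b(w)p$. Thus $D$ has the form (0.2).

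Put $C=-A^{-1}DA$. Over $\Omega$, a local holomorphic frame of $E$ pulls back to $Au$, with $u$ holomorphic and invertible. Since $de(D)=0$, we have $D(Au)=0$, or $Du=Cu$. So $C$ is holomorphic there. As $A=I+O(s)$, $C$ is bounded at infinity, and hence $C=C(w)$. All of $a,b,c,C$ are smooth on $\ov\Omega$.

The map $\iota(w)=e(w,\zeta(w))$ is $C^1$-close to $(-\ov x,\,y+|x|^2,\,z)$, and $\rho\circ\iota=r$. So it is a diffeomorphism of $\ov\Omega$, near $w_0=\iota^{-1}(q)$, onto a neighborhood of $q$ in $X$. At the critical points $(w,\zeta(w))$ we have $d(\rho\circ e)=dr$, and hence $Dr=0$. Since $r_y$ is close to $1$, these points make up $\Sigma$. The system is admissible, because $D^2r\to0$ and $\ov DDr\to1$.

Finally, $e$ pulls the $(1,0)$-forms of $X$ back to the $(1,0)$-forms annihilating $D$, that is, to the span of (0.4). Thus $e|_\Sigma$ is an isomorphism onto $X$. By the equation $Du=Cu$, the frame $A$ identifies $E$ with $E_C$ in the interior, and so up to the boundary. This proves theorem (0.2b).

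\medskip\noindent\textbf{D) Parameters.} Suppose that $\tau:X\to\C^m$ is holomorphic, that $\tau(q)=0$, and that $\del\rho,d\tau_1,\dots,d\tau_m$ are independent at $q$. Suppose also that the Levi form is negative on their common kernel. Then we can take $Z=\tau$ from the start. Indeed, (3.1) is reached by changing only $\xi$ and $v$, and $Z$ needs no correction in A). For $w\in\Omega$ the function $Z\circ e_w$ is holomorphic on $\PP$, so it equals $z$. In this case, then, the normal form has
\[
z=\tau,\qquad c=0 . \tag{3.5}
\]

\section{Extension to the concave side}

To obtain theorem (0.1) we must exhibit $M^3$ as a concave boundary. For the structure alone this is known [16], [1]. We also need the bundle, and holomorphic dependence on parameters. A parabolic equation gives all of this at once.

On the unit sphere $S^3\subset\C^2$ put
\[
L=\ov z_2\del_{z_1}-\ov z_1\del_{z_2},\qquad H=\textstyle\sum(z_j\del_{z_j}-\ov z_j\del_{\ov z_j}).
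\]
Then $[L,\ov L]=H$, $[H,\ov L]=2\ov L$ and $[H,L]=-2L$. These fields are invariant under $SU(2)$. Let $\mathcal H_{jk}$ be the spherical harmonics of bidegree $(j,k)$. On $\mathcal H_{jk}$ we have $H=j-k$. For $k\ge1$, $\ov L$ is $\sqrt{(j+1)k}$ times a unitary map of $\mathcal H_{jk}$ onto $\mathcal H_{j+1,k-1}$.

Let $\lambda$ be the operator equal to $(j+1)(k+1)$ on $\mathcal H_{jk}$. The Folland--Stein space $\mathcal S^l$ [8] has the norm $\|\lambda^{l/2}u\|_{L^2}$. It consists of the functions whose derivatives of order at most $l$ in $L,\ov L$ lie in $L^2$. Since $\mathcal S^4\subset C^0$, Leibniz' rule shows that $\mathcal S^l$ is an algebra for $l\ge8$. We fix such an $l$.

\begin{lemma}
Let the function $\phi_0$ and the matrix $\Gamma_0$ be smooth on $S^3$ and small in $\mathcal S^{l+1}$. Then the CR structure $\ov L+\phi_0L$ and the bundle $\ov L+\phi_0L+\Gamma_0$ are induced by a complex structure and a holomorphic bundle on $S^3\times[0,1)$, whose boundary is strictly concave. If the data are smooth in all variables and holomorphic in a parameter $\tau$, so are the extensions.
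\end{lemma}

\begin{proof}
Outside the unit ball, with $t$ the logarithm of the radius, the $(0,1)$-vectors are spanned by $\ov L$ and $\del_t-H$. We try
\[
W=\ov L+\phi L,\qquad W'=\del_t-(1-\psi)H+(W\psi)L,
\]
and the operators $W+\Gamma$ and $W'+B$ on the bundle. A direct computation shows that
\[
[W'+B,\ W+\Gamma]=-2(1-\psi)(W+\Gamma) \tag{4.1}
\]
holds precisely when
\[
\begin{aligned}
\del_t\phi&=(1-\psi)(H-4)\phi+W^2\psi-(W\psi)L\phi,\\
\del_t\Gamma&=(1-\psi)(H-2)\Gamma+WB-(W\psi)L\Gamma-[B,\Gamma].
\end{aligned} \tag{4.2}
\]
The linear terms on the right are $(H-4)\phi+\ov L{}^2\psi$ and $(H-2)\Gamma+\ov LB$. We are free to choose $\psi$ and $B$. We take $\psi=R\phi$ and $B=R'\Gamma$, where
\[
\begin{aligned}
R&:\mathcal H_{jk}\to\mathcal H_{j-2,k+2},&\ov L{}^2R&=-\lambda-(H-4)&&(j\ge2),\\
R'&:\mathcal H_{jk}\to\mathcal H_{j-1,k+1},&\ov LR'&=-\lambda-(H-2)&&(j\ge1).
\end{aligned}
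\]
For the remaining $j$ we set $R=0$ and $R'=0$. On the scale $\mathcal S^l$, $R$ has order zero and $R'$ has order one. For $j\le1$ we have $4-H=k+4-j$, and for $j=0$ we have $2-H=k+2$. Both are positive and comparable to $\lambda$; this is where the choice of side matters. With $\Phi=(\phi,\Gamma)$, the system (4.2) becomes
\[
\del_t\Phi+\Lambda\Phi=\mathcal N(\Phi).
\]
Here $\Lambda$ is diagonal, positive and comparable to $\lambda$. The map $\mathcal N$ is a sum of products of two or more factors, each linear in $\Phi$. At most one factor in each product has order two, and the others have order at most one.

Let
\[
\mathcal E=L^2(0,1;\mathcal S^{l+2})\cap H^1(0,1;\mathcal S^l)\subset C([0,1];\mathcal S^{l+1}).
\]
Expansion in eigenfunctions shows that $\Phi\mapsto(\del_t\Phi+\Lambda\Phi,\ \Phi|_{t=0})$ is an isomorphism of $\mathcal E$ onto $L^2(0,1;\mathcal S^l)\times\mathcal S^{l+1}$. By the algebra property, $\mathcal N$ is a continuous polynomial map $\mathcal E\to L^2(0,1;\mathcal S^l)$. The inverse function theorem gives a unique small solution, which is a holomorphic function of the small initial value $\Phi_0$.

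The solution map commutes with $SU(2)$. For smooth $\Phi_0$ the map $g\mapsto\Phi_0\circ g$ is smooth from $SU(2)$ to $\mathcal S^{l+1}$. Hence $g\mapsto\Phi\circ g$ is smooth into $\mathcal E$, jointly with $\tau$. As $SU(2)$ is transitive on $S^3$, all derivatives of $\Phi$ along $S^3$ and in $\tau$ are continuous for $0\le t\le1$. The equation then gives the $t$-derivatives.

For small data, $W$ and $W'$ span the $(0,1)$-vectors of an almost complex structure close to that of the exterior of the ball. So the boundary $t=0$ is strictly concave. The structure and the bundle are integrable by (4.1).
\end{proof}

Now let $(M,E,q)$ be as in theorem (0.1). By Darboux's theorem we may take $M$ to be a neighborhood of $q=0$ in the Heisenberg group, with its standard contact planes. After a linear contact automorphism, the two CR structures agree at $0$. Under the non-isotropic dilations, the deformation coefficient and the matrix $\Gamma$ then tend to zero with all derivatives on bounded sets. We cut them off and pass to $S^3$ by the Cayley transform. Lemma (4.1) now applies. The Levi form of the domain $\Omega\subset\C^2$ in theorem (0.2b) is $\ov DDr>0$. Thus theorem (0.1) follows from theorem (0.2).

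\section{Holomorphic families}

We turn to theorem (0.3). It suffices to show that each point of $T$, say $0$, is the center of a ball $T_0$ such that either $T_0\subset T'$ or $T'\cap T_0$ is pluripolar. Indeed, the points of these two kinds form disjoint open sets, $T$ is connected, and locally pluripolar sets are pluripolar [17].

We make the reduction at the end of section 4 for $\tau=0$, and use the same changes for all small $\tau$. We apply lemma (4.1) and adjoin the fields $\del/\del\ov\tau_j$. This realizes $M\times T$ near $(q,0)$ as the boundary of a complex manifold on which $\tau$ is holomorphic. Section 3 gives a normal form with (3.5). Its slice $z=\tau$ is an admissible equation on a domain $\Omega_\tau\subset\C^2$, which represents the member $\tau$ of the family. Let $(x(\tau),y(\tau))\in\del\Omega_\tau$ correspond to $q$.

We claim that $x(\tau)$ and $y(\tau)$ are holomorphic. Write $\theta_0=dy-p\,dx$ and $\theta_1=dp-(a+bp)dx$ on $\del\Sigma\cong M\times T$. The real forms in $\J$ are the multiples of $i\del r=i(r_y\theta_0+r_z\cdot d\tau)$. So a contact form of $M$, pulled back to $M\times T$, is $\theta=\mu\theta_0+\mu'\cdot d\tau$, with $\mu\neq0$. The field $\nu=\del/\del\ov\tau_j$ of $M\times T$ is annihilated by $\theta_0,\theta_1,d\tau$, and its contraction with $d\theta$ is zero. Since $d\theta_0=dx\wedge\theta_1$, this gives
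\[
(\nu\mu)\theta_0+\mu(\nu x)\theta_1+(\nu\mu')\cdot d\tau=0 .
\]
Hence $\nu x=0$ and $\nu y=p\,\nu x=0$, as claimed.

After a holomorphic translation we have $x(\tau)=y(\tau)=0$, so that $r(0,0,\tau)=0$. Since $r_y$ is close to $1$, there are a ball $T_0$ and a $\kappa>0$ such that
\[
\{|x|\le\kappa\delta,\ |y+\delta|\le\kappa\delta\}\times T_0\subset\Omega \tag{5.1}
\]
for all small $\delta>0$. Let $f=(a,b,C)$, which is bounded.

Suppose that $T'\cap T_0$ is not pluripolar. By theorem (0.2a), $f(\cdot,\tau)$ continues across $0$ for each $\tau$ in this set. A countable union of pluripolar sets is pluripolar. So on some non-pluripolar subset $T''$ the continuations exist, and are uniformly bounded, on one bidisc of radius $2\varrho$ about $0$.

Let $f_{jk}(\tau)$ be the Taylor coefficients of $f(\cdot,\tau)$ at $(0,-\delta)$. They are holomorphic on $T_0$. For small $\delta$, Cauchy's estimates give
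\[
|f_{jk}|\le c_0(\kappa\delta)^{-j-k}\ \text{ on }T_0,\qquad |f_{jk}|\le c_0\varrho^{-j-k}\ \text{ on }T''.
\]
The regularized relative extremal function of $T''$ in $T_0$ is negative, because $T''$ is not pluripolar [17]. Let $-\vartheta<0$ be its value at a given $\tau\in T_0$; it does not depend on $\delta$. The two-constants theorem gives
\[
|f_{jk}(\tau)|\le c_0\big((\kappa\delta)^{1-\vartheta}\varrho^{\vartheta}\big)^{-j-k}.
\]
For small $\delta$ we have $(\kappa\delta)^{1-\vartheta}\varrho^\vartheta>2\delta$. The Taylor series of $f(\cdot,\tau)$ then converges on a bidisc containing $0$. By (5.1) the segment from $(0,-\delta)$ to $0$ lies in $\Omega_\tau$, except for its end point. So the sum is a continuation of $f(\cdot,\tau)$ across $0$. By theorem (0.2a) again, $\tau\in T'$. This proves theorem (0.3).

\section{The Heisenberg group and higher dimensions}

\noindent\textbf{A)} Take $r=2\re y+|x|^2$, so that $\del\Omega$ is the Heisenberg group, with $(1,0)$-field $L=\del_x-\ov x\,\del_y$. Then $p=-\ov x$, $\ov DDr=1$ and $D^2r=a-b\ov x$. The forms (0.4) annihilate $L-(a-b\ov x)\ov L$. Smooth CR functions on $\del\Omega$ extend holomorphically to $\Omega$ by Lewy's extension theorem. They continue across a point exactly when they are real analytic there. Changing the sign of $a$, we get a nonlinear form of Lewy's example.

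\begin{corollary}
Let $a,b$ be smooth solutions of $\ov La=\ov Lb=0$ on an open subset of the three-dimensional Heisenberg group, with $|a+b\ov x|<1$. The equation
\[
Lf+(a+b\ov x)\ov Lf=0
\]
has two smooth solutions with independent differentials near a point if and only if $a$ and $b$ are real analytic near that point.
\end{corollary}

For instance, $L+\exp(-1/\sqrt{-y}\,)\ov L$ is real analytic off the origin, and is not embeddable at the origin. When $b=0$ the field is divergence free, so the canonical bundle has a closed section without zeros. That such structures need not be embeddable was first shown by Curry [6], who thereby disproved a conjecture of Trautman.

\medskip\noindent\textbf{B)} Catlin [4] proved the following. If the Levi form of a CR manifold has at least three eigenvalues of one sign, then it is locally the boundary of a complex manifold with boundary, for which these eigenvalues are positive. This applies to Lorentzian signature $(n-2,1)$ when $2n-1\ge9$. The form $h$ in (3.1) is then positive definite, and by (3.3) the domain $\Omega$ is strictly pseudoconvex.

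\begin{corollary}
Every Lorentzian CR manifold of dimension $2n-1\ge9$ is locally the $\del\Sigma$ of an admissible system on a strictly pseudoconvex domain in $\C^n$. It is embeddable exactly where $a,b,c$ continue. On a fixed neighborhood of each point, its structure is a $C^\infty$ limit of CR structures which are embeddable at every point.
\end{corollary}

For the last statement, replace $a(x,y,z)$ by $a(x,y-\delta,z)$, and likewise $b$ and $c$. For small $\delta>0$ the new system is admissible, and its coefficients continue across a fixed piece of $\del\Omega$. They tend to the old ones with all derivatives as $\delta\to0$.

The normal form also shows why the obstruction belongs to exactly one negative eigenvalue. If $X$ has two, then by (3.3) the Levi form of $\Omega$ still has one. Every holomorphic function on $\Omega$ then continues across $w_0$, and the conditions of theorem (0.2a) hold automatically. A strictly pseudoconvex CR manifold is locally a strictly concave boundary [4], [5], so from dimension five on there is no obstruction to embedding it.

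\end{document}
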